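\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Rem}{Remark}[section]
\newcommand\R{{\mathbb{R}}}
\newcommand\C{{\mathbb{C}}}
\newcommand\Z{{\mathbb{Z}}}
\newcommand\Pn{{\mathbb{P}}^{n}}
\newcommand\Ei{E^{\infty}}
\newcommand\ddb{i\partial\bar\partial}
\newcommand\im{\mathrm{Im}\,}

\begin{document}

\title{\LARGE\bf Uniformization of compact spherical $CR$ manifolds of dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every compact spherical $CR$ manifold of dimension at least five has a finite cover which bounds a branched complex hyperbolic manifold with cusps. Branching along a hypersurface is the only obstruction to uniformization by a geometrically finite group. We deduce that uniformization holds for large classes of fundamental groups, with no assumption on curvature, torsion or holonomy.
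\end{abstract}

\noindent
{\bf Keywords:} Spherical $CR$ manifolds, contact sub-symmetric spaces, complex hyperbolic Kleinian groups, Stein fillings, uniformization.\\

\noindent
{\bf Mathematical subject codes:} 32V05, 32V15, 32Q30, 53C24, 22E40, 57M50

\section{Introduction}

The superrigidity theorem of Mok, Siu and Yeung \cite{MSY} covers the irreducible symmetric spaces of non-compact type other than the real and complex hyperbolic spaces. Petit \cite{P} carried their method over to the contact sub-symmetric spaces of \cite{BFG} and met the same exception. His formula is built from the Chern-Moser tensor, so it gives nothing on $SU(d,1)/SU(d)$, where this tensor vanishes. The vanishing changes the nature of the problem. If a compact $CR$ manifold $M$ is locally $CR$ equivalent to a contact sub-symmetric space with non-zero Chern-Moser tensor, then the contact form for which this tensor has norm one makes $M$ locally sub-symmetric. If the tensor vanishes, then $M$ is spherical and has no preferred contact form. To describe such manifolds is the uniformization problem of $CR$ geometry, which goes back to Burns and Shnider \cite{BS}. It has been solved under additional hypotheses: by Miner \cite{Mi} when the holonomy is amenable, by Nemirovski and Shafikov \cite{NS} when $M$ bounds a Stein manifold, by Huang \cite{Hu} for algebraic links of isolated singularities, and by Cheng, Chiu and Yang \cite{CCY} when the $CR$ Yamabe invariant is positive, with a further condition in dimension five (cf. the survey \cite{Ch}). In this article we treat all compact spherical $CR$ manifolds of dimension $2d+1\geq 5$.

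Section 2 fixes the notation. In section 3 we show that the spherical structure extends to a complex hyperbolic structure, in general incomplete, on the regular part of the Stein filling. Section 4 controls its holonomy around the exceptional divisor of a resolution. In section 5 we obtain our first main result (Theorem 5.1): up to a finite cover, $M$ bounds a compact complex manifold carrying a branched complex hyperbolic structure with cusps of finite volume. Section 6 contains the second one (Theorem 6.1): $M$ is the quotient of the domain of discontinuity of a geometrically finite subgroup of $PU(d+1,1)$ if and only if this structure has no branching hypersurface. The main point is that, in the absence of branching, almost every complex geodesic is complete, however complicated the singularities of the filling are. In section 7 we give two conditions which exclude branching. If $\pi_{1}(M)$ is word hyperbolic or CAT(0) of virtual cohomological dimension less than $2d$, or is a cocompact real hyperbolic lattice, then the developing map is injective and the holonomy is faithful and convex cocompact (Theorem 7.1). In particular, if $\pi_{1}(M)$ is free, then $M$ is diffeomorphic to a connected sum of copies of $S^{1}\times S^{2d}$ (Corollary 7.1). The second condition (Theorem 7.2) is a sharp bound on the growth of the holonomy group. Branching does occur, already for quotients of the universal cover of $SU(d,1)/SU(d)$, and it allows the holonomy to be non-discrete (Proposition 7.1). In the branched case we do not decide whether the branching hypersurfaces are totally geodesic, nor whether the cusps lie at infinite distance. Dimension three is not treated.

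\section{Complex hyperbolic space and spherical $CR$ manifolds}

In the whole article $d\geq 2$ and $n=d+1$. The letters $c,C$ denote positive constants, and $a\asymp b$ means $ca\leq b\leq Ca$.\\

\noindent\underline{Complex hyperbolic space}\\

We refer to \cite{Go}. Let $B\subset\C^{n}\subset\Pn$ be the unit ball, $S=\partial B$ and $G=PU(n,1)$. The form $\omega=-\ddb\log(1-|y|^{2})$ is a $G$-invariant K\"ahler form on $B$. Sending a point of $S$ to infinity identifies $B$ with the Siegel domain
$$\{(w,z)\in\C\times\C^{d},\ h:=\im w-|z|^{2}>0\}.$$
In these coordinates the metric and its volume form are
\begin{equation}\label{metric}
|v|^{2}=\frac{|\partial h(v)|^{2}}{h^{2}}+\frac{|dz(v)|^{2}}{h},\qquad
\omega^{n}=C\,h^{-n-1}\,|dw\wedge dz_{1}\wedge\ldots\wedge dz_{d}|^{2}.
\end{equation}
By the Schwarz lemma, a holomorphic map from the upper half-plane, with the metric $|d\tau|/(2\,\im\tau)$, to $B$ does not increase lengths. A unipotent element of $G$ other than $1$ has exactly one fixed point in $\overline{B}$, which lies in $S$. The unipotent elements fixing infinity are the maps
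\begin{equation}\label{heis}
(w,z)\mapsto(w+2i\langle z,a\rangle+t+i|a|^{2},\,z+a),\qquad a\in\C^{d},\ t\in\R.
\end{equation}
A complex hyperbolic manifold is a complex manifold with an atlas of holomorphic charts in $B$ whose transition maps belong to $G$. It is not assumed complete.

For a discrete subgroup $\Gamma$ of $G$, let $\Omega(\Gamma)$ be the largest open subset of $S$ on which $\Gamma$ acts properly. The action on $B\cup\Omega(\Gamma)$ is proper, and $\Gamma$ is convex cocompact if the quotient is compact. By \cite{Bo}, a torsion-free $\Gamma$ is geometrically finite if and only if the $1$-neighbourhood of the convex core of $B/\Gamma$ has finite volume. These two properties, and the set $\Omega(\Gamma)$, are shared by a group and its subgroups of finite index.\\

\noindent\underline{Spherical $CR$ manifolds}\\

From now on $M$ is a compact connected spherical $CR$ manifold of dimension $2d+1$, without boundary. Thus $M$ is locally $CR$ diffeomorphic to $S$, or equivalently it is strictly pseudoconvex with zero Chern-Moser tensor \cite{CM}. Local $CR$ diffeomorphisms of $S$ are restrictions of elements of $G$. Hence we have a holonomy homomorphism $\rho:\pi_{1}(M)\to G$ and a $\rho$-equivariant local $CR$ diffeomorphism $\Phi:\tilde{M}\to S$, the developing map. We set $\Gamma=\rho(\pi_{1}(M))$. The map $\Phi$ descends to the holonomy cover $\hat{M}=\tilde{M}/\ker\rho$.

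\begin{Def} The manifold $M$ is called Kleinian if $\Phi:\hat{M}\to S$ is injective.
\end{Def}

We say that $\Gamma$ is neat if no $\mathrm{Ad}\,\gamma$, $\gamma\in\Gamma$, has a root of unity other than $1$ as an eigenvalue. A neat group is torsion-free. Being finitely generated, $\Gamma$ always has a neat subgroup of finite index (\cite{Ra}, Theorem 6.11). The corresponding finite cover of $M$ will be called a neat cover. It has the same holonomy cover as $M$.

\section{Complex hyperbolic structure on the Stein filling}

Extend $\Phi$ to a smooth $\rho$-equivariant map $\tilde{M}\times(-1,1)\to\Pn$ whose derivative in the last variable is transverse to $S$ along $\tilde{M}\times\{0\}$. This is possible because such maps are the sections of a bundle over $M\times(-1,1)$. On a neighbourhood $U$ of $M$ we obtain an atlas with values in $\Pn$ and transition maps in $G$. Since $M$ is strictly pseudoconvex, we may assume that there is a proper strictly plurisubharmonic submersion $r:U\to(-\epsilon,\epsilon)$ such that $M=\{r=0\}$ and the charts send $\{r<0\}$ into $B$.

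As $n\geq 3$, the filling theorem of Rossi applies (\cite{Ro}, \cite{AS}): after decreasing $\epsilon$, $U$ is an open subset of a connected normal Stein space $V^{+}$ in which the complement of $\{r>t\}$ is compact for all $|t|<\epsilon$. The singular set $\Sigma$ of $V^{+}$ is compact and analytic, hence finite. We set
$$V=V^{+}\setminus\{r>0\},\qquad V^{*}=V\setminus\Sigma.$$
Thus $V$ is compact and $V^{*}$ is a connected manifold with boundary $M$. The following lemma is standard (cf. \cite{PP}).

\begin{Le} There is a proper strictly plurisubharmonic function $\psi:V^{*}\to(-\infty,0]$ having $M=\psi^{-1}(0)$ as a regular level. The map $\pi_{1}(M)\to\pi_{1}(V^{*})$ is an isomorphism.
\end{Le}

\noindent{Proof.} Choose a holomorphic map $f:V^{+}\to\C^{k}$ which immerses $V^{*}$ and whose zero set in $V$ is $\Sigma$. Let $\kappa$ be a smooth convex function, constant on $(-\infty,-\epsilon/2]$, with $\kappa'>0$ elsewhere and $\kappa(0)=0$. Extend $\kappa(r)$ to $V$ by a constant. Let $\chi$ be a cut-off function equal to $1$ outside $\{r>-\epsilon/4\}$ and to $0$ near $M$. For small $\eta>0$ the function
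$$\psi=\kappa(r)+\eta\,\chi\,(|f|^{2}+\log|f|^{2})$$
has the required properties. After a small perturbation it is a Morse function. The critical points of $-\psi$ have index at least $n$, so $V^{*}$ is obtained from $M$, up to homotopy, by attaching cells of dimension at least $3$. $\Box$

\begin{Prop} The developing map extends to a $\rho$-equivariant local diffeomorphism $\Phi$ from the universal cover of $V^{*}$ to $\overline{B}$, which is holomorphic in the interior and sends the interior into $B$.
\end{Prop}

\noindent{Proof.} An atlas with values in $\Pn$ and projective transition maps determines a holomorphic projective connection. In each holomorphic coordinate system, such a connection is given by functions $\Pi^{k}_{ij}$. These transform by an affine rule whose coefficients are rational in the derivatives of the change of coordinates. Conversely, for $n\geq 3$, a holomorphic projective connection with zero Weyl tensor comes from a unique maximal atlas of this kind (cf. \cite{KO}).

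Let $F:V^{+}\to\C^{n}$ be holomorphic of generic rank $n$. In the coordinates $F$, the connection of $U$ is given by meromorphic functions on $U$. Now a meromorphic function defined on the connected complement of a compact set, in a normal Stein space of dimension at least $2$, extends meromorphically to the whole space \cite{MP}. We thus obtain a meromorphic projective connection on $V^{+}\setminus\Sigma$, which is holomorphic on $U$. Its polar set is empty or a hypersurface. In the second case its closure would be, by the Remmert-Stein theorem, a compact analytic set of positive dimension in $V^{+}$, which is impossible. Hence the connection is holomorphic. Its Weyl tensor vanishes on $U$, and so everywhere.

The developing map of this projective structure extends $\Phi$, with values in $\Pn$. By Lemma 3.1 its holonomy is $\rho$, which preserves $B$. Consequently
$$K=\{x\in V^{*}\setminus M,\ \Phi(x)\notin B\}$$
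is well defined. It does not meet $U$, so it is closed in $V^{*}$. Suppose that $K$ is not empty. Then $\psi$ attains its maximum on $K$ at a point $x$. Through any point of $\Pn\setminus B$ there passes a projective hyperplane disjoint from $B$. Therefore $K$ contains a germ of complex hypersurface through $x$. The restriction of $\psi$ to this germ is strictly plurisubharmonic and has a maximum at $x$, a contradiction. $\Box$

\section{Holonomy around the exceptional divisor}

By Hironaka's theorem we can blow up an ideal sheaf with zero set $\Sigma$ so as to obtain a resolution $X\to V$ in which the preimage of $\Sigma$ is a simple normal crossing divisor $E=\bigcup E_{i}$. Then $X$ is a compact complex manifold with boundary $M$, and $X\setminus E=V^{*}$. The ideal sheaf defines a divisor
$$A=\sum a_{i}E_{i},\qquad a_{i}>0,$$
such that $-A$ is ample on every $E_{i}$. Let $\mu_{i}\in\pi_{1}(V^{*})=\pi_{1}(M)$ be the class, defined up to conjugacy, of a small positive loop around $E_{i}$. We call it the meridian of $E_{i}$.

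\begin{Prop} (i) If $\Gamma$ is neat, then every $\rho(\mu_{i})$ is unipotent.\\
(ii) If $\pi_{1}(M)$ is word hyperbolic, or is a CAT(0) group, then every $\mu_{i}$ has finite order.
\end{Prop}

Here a CAT(0) group is a group acting properly and cocompactly by isometries on a proper CAT(0) space. Assertion (i) is a case of Kashiwara's theorem that quasi-unipotence is a condition in codimension one \cite{Ka}. We derive both assertions from one lemma. It combines a relation of Mumford \cite{Mu} with a comparison of translation lengths familiar from nonpositively curved graph manifolds (cf. \cite{BuS}).

\begin{Le} Let $l:\pi_{1}(M)\to\R$ be invariant under conjugation. Assume that, whenever $l(g)>0$, there is a homomorphism $\chi_{g}$ from the centralizer of $g$ to $\R$ with $\chi_{g}\leq l$ and $\chi_{g}(g)=l(g)$. Then $l(\mu_{i})\leq 0$ for all $i$.
\end{Le}

\noindent{Proof.} Suppose that $t=\max_{j}l(\mu_{j})/a_{j}$ is positive, and let it be attained for $j=i$. Let $Y\subset E_{i}$ be a general complete intersection curve. It is smooth and connected, and it meets the other components of $E$ transversally, one at a time. Remove from $Y$ a small disc around each intersection point $y$. Let $T$ be the normal circle bundle of $E_{i}$ over the remaining surface, pushed into $V^{*}$.

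The fibre of $T$ represents $\mu_{i}$ and is central in $\pi_{1}(T)$. Hence $\chi_{\mu_{i}}$ induces a homomorphism on $H_{1}(T)$. If $y\in E_{j}$, the boundary of a section over the disc around $y$ is a loop $\nu_{y}$ in $T$ which is conjugate to $\mu_{j}$ in $\pi_{1}(V^{*})$. The normal bundle has degree $E_{i}\cdot Y$ on $Y$, which gives Mumford's relation
$$(E_{i}\cdot Y)[\mu_{i}]+\sum_{y}[\nu_{y}]=0\quad{\rm in}\ H_{1}(T).$$
Applying $\chi_{\mu_{i}}$ we obtain
$$0\leq(E_{i}\cdot Y)\,l(\mu_{i})+\sum_{j\neq i}(E_{j}\cdot Y)\,l(\mu_{j})\leq t\,A\cdot Y<0,$$
a contradiction. $\Box$\\

\noindent{Proof of Proposition 4.1.} (i) Fix any absolute value $\|\cdot\|$ on the field $\C$, archimedean or not. Let $l(g)$ be the largest value of $\log\|\lambda\|$ among the eigenvalues $\lambda$ of $\mathrm{Ad}\,\rho(g)$. Let $L_{g}$ be the sum of the generalized eigenspaces for which this value is attained. The centralizer of $g$ preserves $L_{g}$, and
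$$\chi_{g}(g')=\frac{1}{\dim L_{g}}\log\bigl\|\det(\mathrm{Ad}\,\rho(g')|_{L_{g}})\bigr\|$$
satisfies the assumptions of Lemma 4.1. Hence an eigenvalue $\lambda$ of $\mathrm{Ad}\,\rho(\mu_{i})$ satisfies $\|\lambda\|\leq 1$ for every absolute value. It is therefore a non-zero algebraic integer all of whose conjugates lie in the closed unit disc. By Kronecker's theorem it is a root of unity, and by neatness $\lambda=1$.

(ii) We use the standard facts of \cite{BH}, II.6 and III.$\Gamma$.3. For a CAT(0) group, let $l$ be the translation length. If $l(g)>0$, the union of the axes of $g$ splits off a factor $\R$ on which the centralizer of $g$ acts by translations, and this action is $\chi_{g}$. For a word hyperbolic group, let $l$ be the stable word length. If $l(g)>0$, then $\langle g\rangle$ has finite index in the centralizer of $g$, and we set $\chi_{g}(g')=\frac{b}{a}\,l(g)$ when $g'^{a}=g^{b}$ with $a>0$. In both cases Lemma 4.1 gives $l(\mu_{i})=0$, and the elements with $l=0$ have finite order. $\Box$

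\section{Branched complex hyperbolic fillings}

We use the word branched in the sense of \cite{BD}: the developing map is holomorphic and is generically a local biholomorphism.

\begin{Def} Let $X$ be a compact connected complex manifold with boundary $M$, let $E\subset X\setminus M$ be a compact simple normal crossing divisor and let $\Ei$ be a union of components of $E$. We say that $X$ is a branched complex hyperbolic filling of $M$, with cusps along $\Ei$, if $\hat{M}\to M$ extends to a Galois cover $\hat{X}\to X\setminus\Ei$ with group $\Gamma$, and $\Phi$ extends to a smooth equivariant map $\Phi:\hat{X}\to\overline{B}$ such that:\\
(a) $\Phi$ is a local diffeomorphism over $X\setminus E$, and in the interior it is holomorphic with values in $B$.\\
(b) Near a point of $\Ei$, in local coordinates $x$ centred at this point for which $\Ei=\{x_{1}\cdots x_{p}=0\}$, and in suitable Siegel coordinates, $\Phi$ is given by
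\begin{equation}\label{cusp}
w=-i\sum_{j\leq p}c_{j}\log x_{j}+w_{0}(x),\qquad z=z(x),
\end{equation}
where $c_{j}>0$ and $w_{0}$, $z$ are holomorphic across $\Ei$.
\end{Def}

The form $\Phi^{*}\omega$ descends to a semipositive form on $X\setminus(\Ei\cup M)$, which we still denote by $\omega$. In the situation (b), on a small polydisc, we have
\begin{equation}\label{ell}
h\asymp\ell:=1-\sum_{j\leq p}\log|x_{j}|.
\end{equation}

\begin{Th} Every compact spherical $CR$ manifold of dimension at least five has a finite cover which admits a branched complex hyperbolic filling. More precisely, if $\Gamma$ is neat, the resolution $X$ of section 4 is such a filling of $M$, and the complement in $X$ of any neighbourhood of $M$ has finite volume for $\omega$.
\end{Th}

\noindent{Proof.} Assume that $\Gamma$ is neat, and let $\Ei$ be the union of the $E_{i}$ with $\rho(\mu_{i})\neq 1$. The kernel of the surjection $\pi_{1}(V^{*})\to\pi_{1}(X\setminus\Ei)$ is normally generated by the other meridians. Hence $\rho$ factors through $\pi_{1}(X\setminus\Ei)$, and its kernel defines $\hat{X}$. The map of Proposition 3.1 is defined on the part of $\hat{X}$ lying over $V^{*}$. It is bounded, so it extends holomorphically to $\hat{X}$. By the maximum principle it sends the interior into $B$. This proves (a).

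Consider now a unit polydisc as in (b). The holonomies $\gamma_{1},\ldots,\gamma_{p}$ of the loops around $x_{1}=0,\ldots,x_{p}=0$ commute and are different from $1$. They are unipotent by Proposition 4.1. So they have the same fixed point, and we can write them in the form (\ref{heis}), with parameters $(a_{j},t_{j})$.

We first show that $a_{j}=0$. Put $x_{j}=e^{2\pi i\tau}$ and fix the other variables. We obtain a holomorphic map from the upper half-plane to $B$ which intertwines $\tau\mapsto\tau+1$ with $\gamma_{j}$. Along this map, the Schwarz lemma and (\ref{metric}) give
$$|d\log h|\leq\frac{|d\tau|}{\im\tau},\qquad |dz|\leq\frac{\sqrt{h}\,|d\tau|}{2\,\im\tau}.$$
By the first inequality, $h\leq Cs$ on the segment $[is,is+1]$ for $s\geq 1$. Integrating the second one along this segment gives $|a_{j}|\leq Cs^{-1/2}$, and so $a_{j}=0$.

Thus $\gamma_{j}$ is the translation $w\mapsto w+t_{j}$ with $t_{j}\neq 0$, and $z$ and $\im w$ are single-valued. The function $-\im w$ is negative and pluriharmonic outside $\Ei$. It extends to a plurisubharmonic function whose Levi form is a closed positive current supported in $\Ei$. Such a current is a nonnegative combination of the currents of integration on the components. Hence $\im w+\sum c_{j}\log|x_{j}|$ is pluriharmonic on the polydisc for some $c_{j}\geq 0$. This gives the expression of $w$, with $2\pi c_{j}=t_{j}\neq 0$. Since $|z|^{2}<\im w$, the map $z$ is locally square integrable, so it is holomorphic across $\Ei$. This proves (b).

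Finally, by (\ref{metric}), (\ref{cusp}) and (\ref{ell}), the density of $\omega^{n}$ in the coordinates $x$ is at most $C\ell^{-n-1}\sum_{j\leq p}|x_{j}|^{-2}$, which is integrable. $\Box$

\begin{Def} Let $E_{i}$ be a component of $E$ not contained in $\Ei$. We say that $E_{i}$ is collapsed if the restriction of $\Phi$ to its preimage has everywhere rank less than $d$. We say that $E_{i}$ is a branching hypersurface if it is not collapsed and the Jacobian of $\Phi$ vanishes along it.
\end{Def}

Near a general point of a branching hypersurface, $\Phi$ has the form $(x_{1}^{k},x_{2},\ldots,x_{n})$ with $k\geq 2$, for suitable holomorphic coordinates in the source and in the target.

\section{Uniformization of compact spherical $CR$ manifolds}

\begin{Th} Let $M$ be a compact connected spherical $CR$ manifold of dimension at least five, with holonomy group $\Gamma$. Let $X$ be the filling of a neat cover of $M$ given by Theorem 5.1. The following are equivalent:\\
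(i) $M$ is Kleinian.\\
(ii) $X$ has no branching hypersurface.\\
(iii) $\Gamma$ is discrete and geometrically finite, and $\Phi:\hat{M}\to\Omega(\Gamma)$ is a $CR$ diffeomorphism, so that $M=\Omega(\Gamma)/\Gamma$.\\
If they hold and $\Gamma$ is neat, $\Phi$ induces a proper bimeromorphic map from $X\setminus(\Ei\cup M)$ onto $B/\Gamma$, where $X$ is the filling of $M$ itself.
\end{Th}

That (i) implies (iii) is essentially a theorem of Burns, proved in \cite{NR}; we do not use it. The main assertion is that (ii) implies (iii). As Nemirovski and Shafikov do in the smooth Stein case \cite{NS}, we continue the inverse of the developing map to the whole ball. Two lemmas allow us to do this in spite of the singularities.

For a complex hyperbolic manifold $W$ and $x\in W$, let $\delta(x)$ be the minimum of $1$ and of the infimum of the lengths of the paths which start at $x$ and leave every compact subset of $W$. The function $\delta$ is positive and $1$-Lipschitz. Every unit speed geodesic starting at $x$ is defined on $[0,\delta(x))$.

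\begin{Le} Let $W$ be a complex hyperbolic manifold such that
\begin{equation}\label{int}
\int_{\{\delta<1\}}\delta^{-2}\,\omega^{n}<\infty.
\end{equation}
Then, for almost every unit tangent vector $v$, the exponential map is defined on the whole complex line $\C v$.
\end{Le}

\noindent{Proof.} Let $F=\delta^{-2}$ on $\{\delta<1\}$ and $F=0$ elsewhere. Let $R(v)\in(0,\infty]$ be the radius of the largest open disc of $\C v$, centred at $0$, on which $\exp$ is defined. Regard $(t,\theta)$ as polar coordinates on a complex geodesic of $B$. Then
$$e_{v}(t,\theta)=\exp(te^{i\theta}v)$$
is an isometric immersion of the hyperbolic disc $\Delta_{v}$ of radius $R(v)$ into $W$.

The rotation $v\mapsto e^{i\theta}v$ and the geodesic flow at time $t$ are injective and preserve the Liouville measure on their domains. Hence, for fixed $t$ and $\theta$,
$$\int_{\{R>t\}}F(e_{v}(t,\theta))\,dv\leq C\int_{W}F\,\omega^{n}.$$
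We integrate this inequality in $(t,\theta)$ over discs of arbitrarily large radius. It follows that $F\circ e_{v}$ is integrable on $\Delta_{v}$ for almost every $v$ with $R(v)<\infty$.

On the other hand, let $v$ be any vector with $R(v)<\infty$. The $1$-Lipschitz function $\delta\circ e_{v}$ extends to the closure of $\Delta_{v}$. It vanishes at some boundary point $b$, for otherwise all the radial geodesics could be prolonged by a fixed length. Near $b$ we then have $F\circ e_{v}\geq\mathrm{dist}(\,\cdot\,,b)^{-2}$, which is not integrable on $\Delta_{v}$. Hence $R=\infty$ almost everywhere. $\Box$\\

Assume now that $\Gamma$ is neat. Let $Z$ be the union of $\Ei$ and of the set where the Jacobian of $\Phi$ vanishes. It is a union of components of $E$, and
$$W=X\setminus(Z\cup M)$$
is a connected complex hyperbolic manifold containing $V^{*}\setminus M$.

\begin{Le} If $X$ has no branching hypersurface, then $W$ satisfies (\ref{int}).
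\end{Le}

\noindent{Proof.} Near $M$ we have $|v|\geq c\,|dr(v)|/|r|$, so $\delta=1$ in a neighbourhood of $M$. By compactness it is enough to prove the integrability near each point of $Z$.

Choose coordinates centred at such a point with $Z=\{x_{1}\cdots x_{q}=0\}$ and $\Ei=\{x_{1}\cdots x_{p}=0\}$, where $0\leq p\leq q$. By assumption, $\{x_{j}=0\}$ is collapsed for $p<j\leq q$. Formulas (\ref{cusp}) and (\ref{ell}) hold, also when $p=0$. We shrink the polydisc when necessary. Introduce the logarithmic coordinates
$$\zeta_{j}=\log x_{j}\quad(j\leq q),\qquad\zeta_{j}=x_{j}\quad(j>q).$$
The entries of the matrix $D=\partial(w,z)/\partial\zeta$ are holomorphic functions of $x$ on the whole polydisc. Its determinant $J$ does not vanish outside $Z$, so it is the product of a unit and of a monomial in $x_{1},\ldots,x_{q}$.

We examine the minors of order $n-1$ of $D$. Let $p<j\leq q$. A minor which contains the column $j$ is divisible by $x_{j}$, because this column is. A minor which omits it vanishes on $\{x_{j}=0\}$, because this hypersurface is collapsed. So every minor is divisible by $x_{p+1}\cdots x_{q}$. Next, for $j\leq p$, the entries of the column $j$ are divisible by $x_{j}$, except in the row of $w$. Hence each Taylor monomial of a minor contains all of $x_{1},\ldots,x_{p}$ with at most one exception if the minor omits the row of $w$, and with at most two exceptions otherwise. Set
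$$m_{k}=\sum_{I\subset\{1,\ldots,p\},\ |I|\leq k}\quad\prod_{j\leq q,\ j\notin I}|x_{j}|.$$
Then the minors omitting the row of $w$ are $O(m_{1})$, and the others are $O(m_{2})$.

Since $z$ is bounded, (\ref{metric}) and (\ref{ell}) give $|dw(v)|\leq C\ell\,|v|$ and $|dz(v)|\leq C\ell^{1/2}|v|$. By Cramer's rule,
\begin{equation}\label{cramer}
|d\zeta(v)|\leq C\Theta\,|v|,\qquad\Theta=\frac{\ell\,m_{1}+\ell^{1/2}m_{2}}{|J|}.
\end{equation}
The functions $\log\ell$, $\log m_{k}$ and $\log|J|$ have bounded gradient in the coordinates $\zeta$. Therefore $\Theta$ varies by a bounded factor on a Euclidean $\zeta$-ball of fixed small radius centred at any point $x\in W$ of a smaller polydisc. Such a ball has relatively compact image in $W$. By (\ref{cramer}), a path from $x$ which leaves this image has length at least $c/\Theta(x)$. Hence $\delta^{-1}\leq C\Theta$ where $\delta<1$.

Finally $\omega^{n}\asymp|J|^{2}\ell^{-n-1}d\zeta$, where $d\zeta$ now denotes the Lebesgue measure. On $\{\delta<1\}$ we thus have
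$$\delta^{-2}\,\omega^{n}\leq C\,(m_{1}^{2}\,\ell^{1-n}+m_{2}^{2}\,\ell^{-n})\,d\zeta.$$
The only unbounded variables of integration are the $s_{j}=-\log|x_{j}|$, $j\leq q$, and each factor $|x_{j}|^{2}=e^{-2s_{j}}$ is integrable in $s_{j}$. We are left with the integrals
$$\int_{0}^{\infty}\frac{ds}{(1+s)^{n-1}}\qquad{\rm and}\qquad\int_{0}^{\infty}\!\!\int_{0}^{\infty}\frac{ds\,ds'}{(1+s+s')^{n}},$$
which converge because $n\geq 3$. $\Box$\\

\noindent{Proof of Theorem 6.1.} Conditions (i) and (iii) are the same for $M$ and for a neat cover, so we assume that $\Gamma$ is neat and that $X$ fills $M$. Clearly (iii) implies (i).\\

Assume (ii). Let $\hat{W}$ and $\hat{V}^{*}$ be the preimages of $W$ and $V^{*}$ in $\hat{X}$. They are connected. By Lemmas 6.1 and 6.2, there is a point $o\in\hat{W}$ such that $\exp_{o}$ is defined on almost every complex line of $T_{o}\hat{W}$. We may assume that $\Phi(o)=0$. The map
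$$\sigma=\exp_{o}\circ\,(d\Phi_{o})^{-1}\circ\exp_{0}^{-1}$$
is then defined on an open set $\mathcal{O}\subset B$ which contains $L\cap B$ for almost every complex line $L$ through $0$. Since $\Phi$ is a local isometry, $\Phi\circ\sigma$ is the identity. In particular $\sigma$ is holomorphic.

Let $f$ be a holomorphic function on $V^{+}$. We also write $f$ for its pull-back to $\hat{X}$, which is bounded by $\max_{V}|f|$. Let $\sum f_{k}$ be the expansion of $f\circ\sigma$ at $0$ in homogeneous polynomials. The Cauchy inequalities give $|f_{k}|\leq\max_{V}|f|$ on each disc $L\cap B$ contained in $\mathcal{O}$, hence on $B$ by density. So the series converges to a holomorphic function $f^{B}$ on $B$. We have $f^{B}\circ\Phi=f$ near $o$, and therefore
\begin{equation}\label{factor}
f^{B}\circ\Phi=f\quad{\rm on}\ \hat{W}.
\end{equation}

Let $a,b$ be interior points of $\hat{V}^{*}$ with $\Phi(a)=\Phi(b)$. There is a biholomorphism $\varphi$ from a neighbourhood of $a$ to a neighbourhood of $b$ with $\varphi(a)=b$ and $\Phi\circ\varphi=\Phi$. By (\ref{factor}), $f\circ\varphi=f$ for all $f$. These functions separate the points of $V^{*}$, so $\varphi$ agrees near $a$ with a deck transformation $\gamma\in\Gamma$. Then $\gamma\circ\Phi=\Phi$ near $a$, which gives $\gamma=1$ and $a=b$. Thus the local diffeomorphism $\Phi:\hat{V}^{*}\to\overline{B}$ is injective in the interior, and hence everywhere.

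It follows that $\Gamma$ acts properly on the open set $\Phi(\hat{V}^{*})$. So $\Gamma$ is discrete, $\Phi(\hat{M})\subset\Omega(\Gamma)$, and $V^{*}$ is an open subset of the manifold with boundary
$$N=(B\cup\Omega(\Gamma))/\Gamma.$$
Its complement has measure zero, because $\Phi(\hat{W})$ contains $\mathcal{O}$ and $E$ has measure zero. By Theorem 5.1, the complement in $N$ of any neighbourhood of the compact set $M$ has finite volume. Every neighbourhood of a point of $\partial N$ has infinite volume, so $\partial N=M$. The $1$-neighbourhood of the convex core does not accumulate at $\partial N$, so it has finite volume. This proves (iii).\\

Assume (i). Then $\Gamma$ acts properly on the open subset $\Phi(\hat{M})$ of $S$. So it is discrete, and $\Phi$ induces a map $\phi:X\setminus\Ei\to N$, with $N$ as above. When $x$ tends to $\Ei$, the height $h$ in (\ref{cusp}) tends to infinity. The non-trivial element $w\mapsto w+2\pi c_{1}$ of $\Gamma$ then moves $\Phi(x)$ by a distance which tends to $0$. On the other hand, the injectivity radius of $B/\Gamma$ is bounded below at the interior points of any compact subset of $N$. Hence $\phi$ is proper.

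A point of $\phi(M)$ has exactly one preimage, at which $\phi$ is a local diffeomorphism. By properness the nearby points also have exactly one preimage. So the proper holomorphic map $X\setminus(\Ei\cup M)\to B/\Gamma$ has degree one, that is, it is bimeromorphic. A branching hypersurface would give an open set of points with at least two preimages. This proves (ii) and the last assertion. $\Box$

\section{Rigidity results for spherical $CR$ structures}

We begin with a condition which involves only the fundamental group.

\begin{Th} Let $M$ be a compact connected spherical $CR$ manifold of dimension $2d+1\geq 5$. Assume that $\pi_{1}(M)$ satisfies one of the following conditions:\\
(a) It is word hyperbolic or CAT(0), and it has a subgroup of finite index of cohomological dimension less than $2d$.\\
(b) It is isomorphic to a cocompact lattice of $SO(m,1)$ for some $m\geq 2$.\\
Then $\rho$ is injective, $\Gamma$ is convex cocompact and $\Phi:\tilde{M}\to\Omega(\Gamma)$ is a $CR$ diffeomorphism. In particular $M=\Omega(\Gamma)/\Gamma$ and $\pi_{1}(M)$ is word hyperbolic.
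\end{Th}

\noindent{Proof.} If $\Phi$ is injective on $\tilde{M}$, then $\rho$ is injective. So the conclusion passes from a finite cover of $M$ to $M$. We may therefore assume that $\Gamma$ is neat, that $\pi=\pi_{1}(M)$ is torsion-free and, in case (a), that $\pi$ has cohomological dimension less than $2d$. By Proposition 4.1 all the meridians are trivial. Hence $\Ei$ is empty and $\pi_{1}(X)=\pi$.

The form $\omega$ is a multiple of the curvature of the canonical bundle of $B$, which is $G$-equivariant, and $B$ is contractible. Thus the class of $\omega$ on $X\setminus M$ is the pull-back of a class of $H^{2}(\pi,\R)$ by the classifying map $X\to K(\pi,1)$. The image of $[E_{i}]$ in $H_{2d}(\pi,\R)$ is zero. This is clear in case (a). In case (b) it follows from Sampson's theorem (\cite{Sa}, cf. \cite{CT}): a continuous map from a compact K\"ahler manifold to a compact real hyperbolic manifold is zero on real homology in degrees greater than $2$. Consequently $\int_{E_{i}}\omega^{d}=0$. As $\omega$ is semipositive, every $E_{i}$ is collapsed.

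By Theorem 6.1, $\Phi:\hat{M}\to\Omega(\Gamma)$ is a diffeomorphism and the compact manifold $X$ maps onto $(B\cup\Omega(\Gamma))/\Gamma$. Hence $\Gamma$ is convex cocompact. A proper bimeromorphic map between complex manifolds induces an isomorphism of fundamental groups. So $\rho:\pi\to\Gamma$ is an isomorphism and $\hat{M}=\tilde{M}$. $\Box$

\begin{Cor} A compact connected spherical $CR$ manifold of dimension $2d+1\geq 5$ whose fundamental group is free of rank $k$ is diffeomorphic to the connected sum of $k$ copies of $S^{1}\times S^{2d}$.
\end{Cor}

\noindent{Proof.} By Theorem 7.1, $M$ bounds the compact oriented aspherical manifold $N=(B\cup\Omega(\Gamma))/\Gamma$, of dimension at least $6$, and $\pi_{1}(M)\to\pi_{1}(N)$ is an isomorphism. Let $H$ be a regular neighbourhood of a bouquet of $k$ circles, embedded in the interior of $N$ by a homotopy equivalence. By general position, excision and duality, the closure of $N\setminus H$ is an $h$-cobordism between $\partial H$ and $M$. The Whitehead group of a free group is trivial \cite{St}, so $M$ is diffeomorphic to $\partial H$ by the $s$-cobordism theorem. $\Box$\\

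The unit tangent bundle of the real hyperbolic space $H^{d+1}$ is a spherical contact sub-symmetric space with torsion (cf. \cite{P}, section 7). For its compact quotients we obtain:

\begin{Cor} Let $M$ be the unit tangent bundle of a compact real hyperbolic manifold of dimension $d+1\geq 3$. Every spherical $CR$ structure on $M$, whatever its contact structure, is Kleinian with faithful convex cocompact holonomy. It is determined up to $CR$ diffeomorphism by its holonomy group.
\end{Cor}

\noindent{Proof.} The fibre $S^{d}$ is simply connected, so $\pi_{1}(M)$ is the fundamental group of the base, and Theorem 7.1 applies. $\Box$\\

We now give a condition on the holonomy group. The use of a Poincar\'e series to exclude compact subvarieties is inspired by Dey and Kapovich \cite{DK}.

\begin{Th} Let $M$ be a compact connected spherical $CR$ manifold of dimension $2d+1\geq 5$. If
$$\sum_{\gamma\in\Gamma}(1-|\gamma(0)|^{2})^{d}<\infty,$$
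then $\Gamma$ is geometrically finite and $M=\Omega(\Gamma)/\Gamma$.
\end{Th}

\noindent{Proof.} We may assume that $\Gamma$ is neat. Let $u=1-|y|^{2}$, so that $|\partial\log u|=|y|<1$ for the metric $\omega$. We have
$$\ddb\,u^{d}=d\,u^{d}\,(-\omega+d\,i\partial\log u\wedge\bar\partial\log u).$$
On any complex $d$-plane this gives
$$\ddb\,u^{d}\wedge\omega^{d-1}\leq d\,u^{d}\,(|y|^{2}-1)\,\omega^{d}<0.$$
The series $F=\sum_{\gamma}(u\circ\gamma)^{d}$ converges locally uniformly with its derivatives. It is $\Gamma$-invariant and satisfies $|\partial\log F|\leq d$. Since $\ddb\log F\leq F^{-1}\ddb F$, the form $\ddb\log F\wedge\omega^{d-1}$ is negative on every complex $d$-plane.

Let $E_{i}\not\subset\Ei$. Endow $E_{i}\setminus\Ei$ with a complete metric of finite volume which is equivalent near $\Ei$ to
$$\sum_{j\leq p}\frac{|dx_{j}|^{2}}{|x_{j}|^{2}\log^{2}|x_{j}|}+\sum_{j>p}|dx_{j}|^{2}.$$
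By (\ref{metric}), (\ref{cusp}) and (\ref{ell}), $\omega$ is bounded for this metric. So is the form $\alpha=i\bar\partial\log(F\circ\Phi)\wedge\omega^{d-1}$. Moreover $d\alpha\leq 0$ on $E_{i}\setminus\Ei$, with strict inequality where $\Phi|_{E_{i}}$ has rank $d$. Stokes' formula, with cut-off functions whose gradients tend uniformly to $0$, gives $\int d\alpha=0$. Hence $E_{i}$ is collapsed, and Theorem 6.1 applies. $\Box$

\begin{Rem} For a convex cocompact group, positive $CR$ Yamabe invariant corresponds to the convergence of the above series for some exponent less than $d/2$ \cite{Wa}.
\end{Rem}

The next proposition shows that the exponent $d$ is sharp, and that branching cannot be removed from Theorem 5.1 by passing to finite covers or quotients.

\begin{Prop} Let $d\geq 2$.\\
(i) Some compact quotients of the universal cover of $SU(d,1)/SU(d)$ are not Kleinian, although $\sum_{\gamma\in\Gamma}(1-|\gamma(0)|^{2})^{s}<\infty$ for all $s>d$.\\
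(ii) There are compact spherical $CR$ manifolds of dimension $2d+1$ whose holonomy group is not discrete.
\end{Prop}

\noindent{Proof.} (i) The subgroup $SU(d,1)$ of $G$ acts transitively on $\Omega_{0}=S\setminus\{y_{n}=0\}$ with stabilizer $SU(d)$, and $\pi_{1}(\Omega_{0})=\pi_{1}(SU(d,1))=\Z$. Let $\Lambda\subset SU(d,1)$ be a torsion-free cocompact arithmetic lattice of simple type. By a theorem of Stover and Toledo \cite{ST}, its preimage in the universal cover of $SU(d,1)$ is residually finite. This preimage therefore has a subgroup $\Lambda_{1}$ of finite index which meets $\Z$ in $k\Z$ with $k\geq 2$. Let $M_{1}=\tilde{\Omega}_{0}/\Lambda_{1}$. Its holonomy cover is a $k$-fold cover of $\Omega_{0}$, so $M_{1}$ is not Kleinian. Its holonomy group $\Lambda_{0}$ is a cocompact lattice of $SU(d,1)$, so the series converges for $s>d$.

(ii) Choose a small open ball $O\subset\Omega_{0}$ which embeds in $\Omega_{0}/\Lambda_{0}$. Two of the $k$ sheets of $\hat{M}_{1}$ over $O$ project to disjoint copies $O_{1},O_{2}$ of $O$ in $M_{1}$. Let $P\subset O$ be a closed ball and, for $\gamma\in G$, let $P_{\gamma}=\gamma(S\setminus\mathrm{int}\,P)$. The condition $P_{\gamma}\subset O\setminus P$ is open, and it is satisfied by large powers of a suitable loxodromic element. So we can find $\gamma_{1},\gamma_{2}$ satisfying it such that $\gamma_{1}^{-1}\gamma_{2}$ is elliptic of infinite order. For $j=1,2$, remove from $O_{j}$ the interiors of $P$ and $P_{\gamma_{j}}$, and glue the two boundary spheres by $\gamma_{j}$. The result is a compact spherical $CR$ manifold whose holonomy group contains $\gamma_{1}$ and $\gamma_{2}$. $\Box$

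\end{document}
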